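\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Oi}{O(|k|^{-\infty})}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cR}{{\mathcal R}}

\begin{document}

\title[Conductivity of the almost Mathieu operator]
{Low-frequency conductivity and the failure of Mott's law for the almost
Mathieu operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the low-frequency behavior of the Kubo conductivity of the
non-critical almost Mathieu operator with Diophantine frequency. In the
metallic phase at positive temperature, the regular part of the conductivity
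has a non-zero logarithmic mean at zero frequency, which we compute. As a
result, ballistic motion carries an explicit diffusive correction. In the
localized phase Mott's law $\nu^2\ln^2(1/\nu)$ fails. At positive
temperature the optimal power of the logarithm is one plus the irrationality
exponent. At zero temperature the conductivity decays faster than any power
for almost every Fermi energy, and we find the optimal exponent.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the response to a slowly oscillating electric field of
the almost Mathieu operator $H_\theta=H_{\lambda,\alpha,\theta}$, acting on
$\ell^2(\Z)$ by
\begin{equation}
(H_\theta u)(n)=u(n+1)+u(n-1)+2\lambda\cos 2\pi(\theta+n\alpha)\,u(n).
\end{equation}
Here $\lambda>0$ and $\theta\in\T=\R/\Z$. We always take $\alpha$
Diophantine: its continued fraction denominators $q_n$ satisfy
$$
\tau(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{\ln q_n}<\infty.
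$$
The irrationality exponent of $\alpha$ is $1+\tau(\alpha)$, and
$\tau(\alpha)=1$ for almost every $\alpha$. We write $\Sigma$ for the
spectrum and $N$ for the integrated density of states.

For almost every phase the spectrum is absolutely continuous if $\lambda<1$
and pure point if $\lambda>1$ \cite{J}. This is called a metal-insulator
transition, and we ask what the conductivity is on its two sides.

Let $X$ be the position operator and $J=i[H_\theta,X]$ the current. The
current-current correlation measure is the finite, positive, symmetric
measure on $\R^2$ given by
$$
m(A\times A')=\int_\T\langle\delta_0,J\chi_{A'}(H_\theta)J\chi_A(H_\theta)
\delta_0\rangle\,d\theta .
$$
Let $f(E)=(1+e^{(E-E_F)/T})^{-1}$ be the Fermi function at temperature
$T>0$, and let $f=\chi_{(-\infty,E_F]}$ if $T=0$. The Kubo formula defines
the conductivity measure \cite{KLM,KM}
\begin{equation}\label{kubo}
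\sigma(S)=\pi\int_{E-E'\in S}\frac{f(E')-f(E)}{E-E'}\,dm(E,E'),
\qquad S\subset(0,\infty).
\end{equation}
The Drude atom at the origin is excluded, so $\sigma$ is the regular
(absorptive) part. Following \cite{KLM}, we set
$\bar\sigma(\nu)=\sigma((0,\nu])/\nu$.

For a periodic potential, $\sigma$ vanishes near the origin. The
quasiperiodic metal is different.

\begin{thm}\label{metal}
Let $0<\lambda<1$, $T>0$ and $E_F\in\R$. Then
\begin{equation}\label{res}
\lim_{\nu\to0}\frac1{\ln(1/\nu)}\int_{(\nu,\infty)}\frac{d\sigma(s)}s
=\frac1{\pi|\ln\lambda|}\int_\Sigma|f'(E)|\,dE>0 .
\end{equation}
However, $\bar\sigma(\nu)$ has no finite limit as $\nu\to0$.
\end{thm}

Thus a finite residual conductivity, proportional to the correlation length
$1/|\ln\lambda|$, coexists with the Drude peak. The second statement explains
why a logarithmic mean is used. The same effect appears in the spreading of
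wave packets.

\begin{cor}\label{diff}
Let $0<\lambda<1$ and $v_\lambda^2=m(\{E=E'\})$. Write
$$
\int_\T\|Xe^{-itH_\theta}\delta_0\|^2d\theta=v_\lambda^2t^2+\mathcal D(t)\,t,
\qquad t>0 .
$$
Then $\mathcal D(t)\geq0$ and
$$
\lim_{t_*\to\infty}\frac1{\ln t_*}\int_1^{t_*}\mathcal D(t)\frac{dt}t
=\frac{8(1-\lambda)}{\pi|\ln\lambda|}.
$$
\end{cor}

For a one-dimensional localized system, Mott's law \cite{M} predicts a zero
temperature conductivity of order $\nu^2\ln^2(1/\nu)$. One can test it at a
fixed Fermi energy, or after averaging over Fermi energies. By \eqref{kubo},
positive temperature is such an average, with weight $|f'|$. We show that the
law fails in both senses, and in opposite directions.

By an \emph{edge} we mean an endpoint of a component of
$\R\setminus\Sigma$. For an edge $e$ let
$\kappa_e=\lim(N(E)-N(e))^2/|E-e|$, where $E\to e$ from the side of the
spectrum. These numbers are positive and summable (Lemma \ref{edge}).

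\begin{thm}\label{ins}
Let $\lambda>1$, $T>0$ and $E_F\in\R$.
\begin{enumerate}
\item We have
$\displaystyle\limsup_{\nu\to0}
\frac{\ln(\bar\sigma(\nu)/\nu^2)}{\ln\ln(1/\nu)}=2+\tau(\alpha)\geq3$.
\item The quantity
$\limsup_{\nu\to0}\bar\sigma(\nu)/(\nu^2\ln^3(1/\nu))$ is positive. It is
infinite if $\alpha$ is not of bounded type.
\item If $\alpha$ is of bounded type then, as $\nu\to0$,
$$
\int_{(\nu,\infty)}\frac{d\sigma(s)}{s^3}\sim
\frac{\pi\sum_e\kappa_e|f'(e)|}{24\ln^3\lambda}\,
\ln^3(1/\nu)\,\ln\ln(1/\nu).
$$
\end{enumerate}
\end{thm}

\begin{rem}
Mott's law would give order $\ln^3(1/\nu)$ in (3). So even for the golden
mean, and even after averaging over $\nu$, it is off by a factor
$\ln\ln(1/\nu)$.
\end{rem}

\begin{thm}\label{zero}
Let $\lambda\neq1$ and $T=0$. For Lebesgue almost every $E_F\in\Sigma$,
$$
\liminf_{\nu\to0}\frac{\ln\ln(1/\bar\sigma(\nu))}{\ln(1/\nu)}
\geq\frac1{\tau(\alpha)},
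$$
with equality if $\lambda>1$.
\end{thm}

\subsection{Further perspective}

The rigorous study of Mott's law began with Klein, Lenoble and M\"uller
\cite{KLM}. They proved $\bar\sigma(\nu)\leq C\nu^2\ln^{d+2}(1/\nu)$ in the
localized regime of the $d$-dimensional Anderson model, and recorded the
belief in physics that the law holds irrespective of model details. By
Theorem \ref{ins}(2), for almost every $\alpha$ even their weaker bound fails
for the almost Mathieu operator at positive temperature.

Among quasiperiodic operators, the exactly solvable Maryland model is known
to have exponentially small conductivity at low frequency \cite{PGF,FP}. That
model has neither gaps nor a metallic phase. For the almost Mathieu operator,
the work we know of is heuristic or numerical. Gopalakrishnan \cite{G} argued
that the conductivity of the insulator has spikes, so that presumably Mott's
law has no range of validity, and left the actual behavior open. Liquito,
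Gon\c calves, Amorim and Castro \cite{LGAC} recently observed an effective
optical gap at $T=0$, and resonant peaks at $T>0$. They traced the peaks to
pairs of states facing each other across a spectral gap, and this is the
mechanism behind Theorems \ref{metal} and \ref{ins}. We are not aware of
earlier rigorous asymptotics in either phase. The leading, ballistic, term in
Corollary \ref{diff} is well understood \cite{K,GK}.

Mott's argument reduces the problem to two-level systems; see \cite{KLP} for
a systematic version. We justify this reduction near each small gap, for
every $\lambda>1$. By Aubry duality the same two-level systems govern the
metal. Each has two parameters: the length of the gap, and the density of
states around it. The exponential rate of the first is known
\cite{LYZZ,GYZ}. We control the second through the product formula for
reflectionless measures \cite{C,SY}, which Wang and Zhou \cite{WZ} recently
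used to describe square-root profiles at the edges. The metal depends on the
mean of the reciprocal density over the gaps, which is finite. The insulator
depends on the mean of the density itself. This diverges at the edges, and
the divergence is what breaks Mott's law.

\begin{rem}
We do not treat $\lambda=1$ or Liouville frequencies, and we do not prove
equality in Theorem \ref{zero} for $\lambda<1$.
\end{rem}

\section{Preliminaries}

From now on $\lambda>1$, and the metal is the operator with coupling
$1/\lambda$. For $x\in\R$ or $\T$, $\|x\|$ is the distance to $\Z$ and
$\{x\}$ is the fractional part. Fix any $\tau>\tau(\alpha)$, so that
$\|k\alpha\|\geq c|k|^{-\tau}$ for $k\neq0$. The letters $C,c$ denote
positive constants depending on $\lambda,\alpha,\tau,f$. A quantity is $\Oi$
if it is $O(|k|^{-p})$ for every $p$.

\subsection{Duality}\label{duality}

Let $(Uu)(n)=u(n+1)$ and $(Vu)(n)=e^{2\pi i(\theta+n\alpha)}u(n)$. Then
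$H_\theta=U+U^*+\lambda(V+V^*)$ and $J=i(U-U^*)$. Set
$$
W_\theta=\partial_\theta H_\theta=2\pi i\lambda(V-V^*).
$$
The substitution $(U,V)\mapsto(V,U^*)$ preserves the relation
$UV=e^{2\pi i\alpha}VU$ and the trace
$\int\langle\delta_0,\cdot\,\delta_0\rangle d\theta$. It takes the pair
$(H_{1/\lambda,\alpha,\theta},J)$ to
$(H_\theta/\lambda,W_\theta/2\pi\lambda)$. Comparing moments, we see that the
metal has integrated density of states $E\mapsto N(\lambda E)$. Its
correlation measure is the image of $(2\pi\lambda)^{-2}m^W$ under
$(E,E')\mapsto(E/\lambda,E'/\lambda)$, where $m^W$ is defined like $m$ with
$W_\theta$ in place of $J$.

\subsection{The spectrum}

For $k\neq0$ let $G_k=(E_k^-,E_k^+)$ be the gap on which $N=\{k\alpha\}$. By
gap labelling these are all the bounded gaps. Put $\gamma_k=|G_k|$ and
$E_k=E_k^-$. Also put $E_0^+=\min\Sigma$, $E_0^-=\max\Sigma$ and
$G_0=\R\setminus[E_0^+,E_0^-]$. We use the following known facts.

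\begin{itemize}
\item[(F1)] $N$ is $1/2$-H\"older and absolutely continuous, and all $G_k$
are non-empty \cite[Theorems 1.1--1.3]{AJ}.
\item[(F2)] $\lim_{|k|\to\infty}|k|^{-1}\ln\gamma_k=-\ln\lambda$
\cite[Theorem 1.1]{GYZ}. See also \cite{LYZZ} and Remark \ref{gaps}.
\item[(F3)] The Lyapunov exponent $L(z)=\int\ln|E-z|\,dN(E)$ is at least
$\ln\lambda$ for all complex $z$, with equality on $\Sigma$ \cite{H,BJ}.
\item[(F4)] $N'\geq c$ almost everywhere on $\Sigma$. This is the
Deift--Simon inequality \cite{DS} for the metal.
\item[(F5)] The spectrum of the metal has measure $4(1-1/\lambda)$
\cite{JKr}.
\end{itemize}

Define $E(\theta)=\min\{E\in\Sigma:N(E)=1-2\|\theta\|\}$. This function is
even and decreases on $[0,1/2]$. It jumps across $G_k$ at
$\theta_k=(1-\{k\alpha\})/2$, and $2\theta_k+k\alpha\in\Z$. By (F1),
\begin{gather}
|E(\theta)-E(\theta')|\geq c\min\{\|\theta-\theta'\|,\|\theta+\theta'\|\}^2,
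\label{sep}\\
\dist(G_j,G_k)\geq c\|(j-k)\alpha\|^2.\label{gsep}
\end{gather}
Let $\Delta_k(\theta)=|E(\theta)-E(\theta+k\alpha)|$. If
$\theta=\theta_k+t\in[0,1/2]$, then $E(\theta+k\alpha)=E(\theta_k-t)$ and
$2|t|\leq1-\|k\alpha\|$. Hence
\begin{equation}\label{low}
\Delta_k(\theta)\geq c\min\{|t|,\|k\alpha\|\}^2,\qquad\text{and}\qquad
\Delta_k(\theta)\geq\gamma_k\ \text{ if }\ 0<|t|<\|k\alpha\|/2 .
\end{equation}

\subsection{Almost localization}

We need the following case of the almost localization theorem of Avila and
Jitomirskaya \cite[Theorem 5.1]{AJ}.

\begin{thm}\label{al}
There is $\epsilon_0>0$ with the following property. Let
$$
r(\theta)=1+\sup\{|k|:\|2\theta-k\alpha\|\leq e^{-\epsilon_0|k|}\}.
$$
If $r(\theta)<\infty$, $H_\theta u=Eu$ and $u(0)=\max|u|=1$, then
$|u(x)|\leq e^{Cr(\theta)-c|x|}$ for all $x\in\Z$.
\end{thm}

Clearly $|\{\theta:r(\theta)>R\}|\leq Ce^{-cR}$.

\section{Estimates on the density of states}

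\subsection{The product formula}

Let $F(z)=\int(E-z)^{-1}dN(E)$. At almost every $E\in\Sigma$, $F$ has a
finite non-zero nontangential limit. Since $L$ is continuous by (F1), at such
a point
$$
L(E+se^{i\vartheta})-L(E)=-s\operatorname{Re}(e^{i\vartheta}F(E+i0))+o(s),
\qquad0<\vartheta<\pi.
$$
By (F3) this is non-negative, so $\arg F(E+i0)=\pi/2$. On a bounded gap $G_j$
the function $F$ increases. It is therefore negative to the left and positive
to the right of some $\xi_j\in\overline{G_j}$. The exponential representation
of Herglotz functions now gives
$$
F(z)=\frac{-1}{\sqrt{(z-E_0^+)(z-E_0^-)}}
\prod_{j\neq0}\frac{z-\xi_j}{\sqrt{(z-E_j^+)(z-E_j^-)}}.
$$
Let $\pi\phi_0(z)$ be the modulus of the first factor and $\phi_j(z)$ that of
the $j$-th. For real $E\notin\overline{G_j}$,
\begin{equation}\label{phi}
|\ln\phi_j(E)|\leq\frac12\ln\Big(1+\frac{\gamma_j}{\dist(E,G_j)}\Big)
\quad(j\neq0),\qquad|(\ln\phi_j)'(E)|\leq\frac2{\dist(E,G_j)}.
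\end{equation}

For $R\geq1$ set $\Phi_R=\prod_{|j|<R}\phi_j$. Let $Z_R$ be the union of the
$\sqrt{\gamma_j}$-neighborhoods of the $G_j$ with $|j|\geq R$. By (F1) and
(F2), $|Z_R|+dN(Z_R)\leq Ce^{-cR}$. On vertical lines avoiding $Z_R$ the tail
of the product converges uniformly. Therefore
\begin{equation}\label{prod}
N'(E)=\Phi_R(E)(1+O(e^{-cR}))\qquad\text{for a.e. }E\in\Sigma\setminus Z_R .
\end{equation}
We define the \emph{density around the gap} $G_k$, $k\neq0$, by
$$
\varrho_k=\prod_{j\neq k}\phi_j(E_k).
$$
By \eqref{gsep} and \eqref{phi} the product converges, and
\begin{equation}\label{trunc}
|\ln\varrho_k-\ln\Phi_R(E_k)|\leq C|k|^{2\tau}e^{-cR},\qquad1\leq R\leq|k| .
\end{equation}

\subsection{Individual gaps}

\begin{lemma}\label{upper}
We have $\varrho_k\leq C\sum_{j\neq k}e^{-c|j|}\|(k-j)\alpha\|^{-1}$. In
particular $\varrho_k\leq C|k|^\tau$, and
$\sum_{0<|k|\leq K}\varrho_k\leq CK^\tau\ln K$ for $K\geq2$. The same bounds
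hold with $E_k^+$ in place of $E_k$.
\end{lemma}

\begin{proof}
For $j\neq k$ put $d_j=\|(k-j)\alpha\|$ and $y_j=e^{-a|j|}/d_j$. If $a>0$ is
small, \eqref{gsep} and \eqref{phi} give
$\phi_j(E_k^\pm)\leq1+Ce^{-a|j|}y_j$, also for $j=0$. Let $i$ maximize $y_j$,
so that $y_i\geq y_0\geq2$. For $j\neq i,k$,
$$
y_j=\min\{y_i,y_j\}\leq\frac1{\max\{d_i,d_j\}}\leq\frac2{\|(i-j)\alpha\|}
\leq C|i-j|^\tau .
$$
The product over these $j$ is thus at most $\exp(C\ln^2(2+|i|))$. The $i$-th
factor is at most $Cy_i$, so $\varrho_k\leq Ce^{-a|i|/2}/d_i$. Finally, the
points $n\alpha$, $|n|\leq K$, are $cK^{-\tau}$-separated. Hence
$\sum_{0<|n|\leq K}\|n\alpha\|^{-1}\leq CK^\tau\ln K$, which gives the bound
on the sum.
\end{proof}

Put $s_k=\exp(-\ln^2|k|)$.

\begin{lemma}\label{local}
We have $\varrho_k\geq c$. If $|k|$ is large and $0<t\leq s_k$, then
$|E(\theta_k\mp t)-E_k^\pm|\leq Ct$. If also $t\geq s_k/2$, then
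$$
E(\theta_k-t)-E(\theta_k+t)=\frac{4t}{\varrho_k}(1+\Oi).
$$
\end{lemma}

\begin{proof}
Let $I=[E(\theta_k+t),E(\theta_k-t)]$. Then $dN(I)=4t$, so
$|I\cap\Sigma|\leq Ct$ by (F4). Any gap $G_j\subset I$ with $j\neq k$ has
$\|(j-k)\alpha\|\leq2t$, hence $|j|\geq ct^{-1/\tau}$. These gaps have total
length at most $Ct$, so $|I\setminus G_k|\leq Ct$.

Now let $t\geq s_k/2$ and $R=|k|^{1/2}$. The sets $G_j$, $|j|<R$, are at
distance at least $|k|^{-C}$ from $I$. By \eqref{phi}--\eqref{trunc},
$N'=\varrho_k(1+\Oi)$ almost everywhere on $I\setminus Z_R\subset\Sigma$.
Both $|Z_R|$ and $dN(Z_R)$ are $t\cdot\Oi$, and $\varrho_k\leq C|k|^\tau$.
Integration gives the formula for $|I|$, and (F4) gives $\varrho_k\geq c$.
\end{proof}

For an edge $e=E_j^\pm$ put $d_e(k)=\{\pm(k-j)\alpha\}$. When it is small,
this number equals $|N(E_k)-N(e)|$. Square-root behavior of $N$ at the edges
is known (see \cite{WZ}). What we need is its counterpart for $\varrho_k$.

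\begin{lemma}\label{edge}
For $e=E_j^\pm$, the limit $\kappa_e$ exists and $0<\kappa_e\leq Ce^{-c|j|}$.
Fix $\epsilon>0$. If $|k|\to\infty$ with $d_e(k)\leq|k|^{-\epsilon}$, then
$\varrho_kd_e(k)\to\kappa_e/2$.
\end{lemma}

\begin{proof}
Let $I_s$ be the interval of length $s$ adjacent to $e$ on the side of the
spectrum, and let $R=\ln^2(1/s)$. By \eqref{gsep} and \eqref{phi}, as $s\to0$,
$\Phi_R/\phi_j$ tends to $P_e=\prod_{i\neq j}\phi_i(e)\in(0,\infty)$ uniformly
on $I_s$. Also $|E-e|^{1/2}\phi_j(E)$ has a finite limit at $e$, which is at
most $\sqrt{\gamma_j}$ if $j\neq0$. So for some $a_e\geq0$,
$$
\Phi_R(E)=(a_e+o(1))|E-e|^{-1/2}\qquad\text{on }I_s.
$$
We have $I_s\setminus Z_R\subset\Sigma$, and $|Z_R|+dN(Z_R)$ is smaller than
any power of $s$. If $a_e=0$, then $\xi_j=e$ and $\Phi_R=o(1)$ on $I_s$,
contradicting \eqref{prod} and (F4). So $a_e>0$, and \eqref{prod} gives
$dN(I_s)\sim2a_e\sqrt s$. Thus $\kappa_e=4a_e^2$. For $j\neq0$, Lemma
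\ref{upper} gives $\kappa_e\leq4\gamma_jP_e^2\leq Ce^{-c|j|}$.

For the last claim take $s=|E_k-e|$. Then $d_e(k)\sim2a_e\sqrt s$, so $R$ is
comparable to $\ln^2|k|$. By \eqref{trunc},
$\varrho_k\sim a_es^{-1/2}\sim2a_e^2/d_e(k)$.
\end{proof}

\subsection{Averages over the gaps}

\begin{lemma}\label{mean}
Let $g$ be positive and continuous on $\Sigma$. As $K\to\infty$,
\begin{equation}\label{mean1}
\sum_{0<|k|\leq K}\frac{g(E_k)}{\varrho_k}\sim2K\int_\Sigma g\,dE .
\end{equation}
If $\alpha$ is of bounded type, then also
\begin{equation}\label{mean2}
\sum_{0<|k|\leq K}k^2g(E_k)\varrho_k\sim\frac{K^3\ln K}3\sum_e\kappa_eg(e).
\end{equation}
\end{lemma}

\begin{proof}
Fix $R$. Call $k$ \emph{generic} if $|k|\geq R$ and
$\|(k-j)\alpha\|\geq\gamma_j^{1/4}$ for all $j\neq k$ with $|j|\geq R$. The
integers $n$ with $\|n\alpha\|<\gamma_j^{1/4}$ are $ce^{c|j|}$-separated and
include $0$. So each $j$ rules out at most $C(K+|j|)e^{-c|j|}$ values of $k$
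in $[-K,K]$, and the non-generic $k$ have upper density at most $Ce^{-cR}$.
For generic $k$, \eqref{gsep} and \eqref{phi} give
$\varrho_k=\Phi_R(E_k)(1+O(e^{-cR}))$.

Let $C_0$ bound all $1/\varrho_k$, and $1/N'$ almost everywhere on $\Sigma$.
The function $\Psi_R=\min\{C_0,1/\Phi_R\}$ is continuous on $\Sigma$. Since
$N(E_k)=\{k\alpha\}$, the points $E_k$ are equidistributed with respect to
$dN$. Hence the left side of \eqref{mean1} is
$2K(\int g\Psi_R\,dN+O(e^{-cR})+o(1))$. As $R\to\infty$, the integral tends to
$\int(g/N')\,dN=\int_\Sigma g\,dE$ by \eqref{prod}. This proves
\eqref{mean1}.

Let $\alpha$ be of bounded type, and fix $R$ and $0<\epsilon<1$. Any $2K+1$
consecutive multiples of $\alpha$ are $c/K$-separated. For each edge
$e=E_j^\pm$ with $|j|\leq R$ put
$$
\mathcal K_e=\{k:0<|k|\leq K,\ 0<d_e(k)\leq K^{-\epsilon}\}.
$$
For large $K$ these sets are disjoint. By separation and Lemma \ref{upper},
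the sum of $\varrho_k$ over the remaining $k$ is at most
$C(\epsilon+e^{-cR})K\ln K$ for large $K$.

The classical logarithmic discrepancy bound for bounded type and summation by
parts give
$$
\sum_{|k|\leq K,\ 0<d_e(k)\leq y}k^2=\tfrac23K^3y+O(K^2\ln K),\qquad0<y<1 .
$$
Integrate $1/y$ against this function over
$K^{-1}\ln K<y\leq K^{-\epsilon}$. By separation, the terms with smaller
$d_e(k)$ add only $O(K^3\ln\ln K)$. We get
$$
\sum_{k\in\mathcal K_e}\frac{k^2}{d_e(k)}\sim\tfrac23(1-\epsilon)K^3\ln K.
$$
By Lemma \ref{edge}, $g(E_k)\varrho_k\sim g(e)\kappa_e/(2d_e(k))$ uniformly on
$\mathcal K_e$. Letting $\epsilon\to0$ and $R\to\infty$ proves \eqref{mean2}.
\end{proof}

\section{Estimates on the eigenfunctions}

Labelling eigenfunctions through duality, and proving completeness by a trace
argument, are familiar from \cite{AYZ,JKa}. We need a quantitative link
between the label and the position.

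\begin{lemma}\label{basis}
For almost every $\theta$ we have $2\theta\notin\alpha\Z+\Z$, and $H_\theta$
has a real orthonormal basis of eigenvectors $\psi^\theta_n$, $n\in\Z$, with
distinct eigenvalues $E(\theta+n\alpha)$. Moreover, there is $c_0>0$ such that
for each $M\geq1$ the estimate
\begin{equation}\label{reg}
|\psi_n^\theta(x)|\leq e^{-c_0|x-n|}\qquad\text{whenever}\quad
|x-n|\geq(M+|n|)/10
\end{equation}
holds outside a set of $\theta$ of measure at most $Ce^{-cM}$.
\end{lemma}

We call $\theta$ \emph{$M$-regular} if it has all the properties in the
lemma.

\begin{proof}
For almost every $\theta$ the spectrum is pure point \cite{J},
$2\theta\notin\alpha\Z+\Z$, and $r(\theta+x\alpha)<\infty$ for all $x$. Let
$u$ be a real normalized eigenvector with eigenvalue $E$. By Theorem
\ref{al}, $\hat u(y)=\sum u(x)e^{2\pi ixy}$ is analytic. The sequence
$z_n=e^{2\pi in\theta}\hat u(y+n\alpha)$ solves
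$H_{1/\lambda,\alpha,y}z=(E/\lambda)z$. So the Wronskian
$\operatorname{Im}(e^{2\pi i\theta}\hat u(y+\alpha)\overline{\hat u(y)})$ is
invariant under $y\mapsto y+\alpha$, hence constant. If it were zero,
$\hat u/\overline{\hat u}$ would be an eigenfunction of the rotation with
eigenvalue $e^{-4\pi i\theta}$, which is excluded.

Thus $\hat u$ has no zeros on $\T$. Let $\ell$ be its winding number. The
argument of $z_1/z_0$, as a function of $y$, stays in $(0,\pi)$ or stays in
$(-\pi,0)$. Its mean is $2\pi(\theta+\ell\alpha)$ modulo $2\pi$. Hence
$\operatorname{Re}z_n$ changes sign with density $2\|\theta+\ell\alpha\|$. By
oscillation theory and duality this density is $1-N(E)$. The value
$1-2\|\theta+\ell\alpha\|$ is not a gap label, so $E=E(\theta+\ell\alpha)$.

The numbers $E(\theta+n\alpha)$ are distinct by \eqref{sep}. Let $P_n^\theta$
be the corresponding spectral projections, each of rank at most one. We have
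shown that $\sum_nP_n^\theta=1$. By covariance,
$$
1=\sum_n\int_\T\langle\delta_0,P_n^\theta\delta_0\rangle\,d\theta
=\int_\T\operatorname{rank}P_0^\theta\,d\theta .
$$
So almost surely every label occurs.

Let $|u|$ be maximal at $x_0$, and put $r=r(\theta+x_0\alpha)$. The function
$\operatorname{Re}(e^{-2\pi ix_0y}\hat u(y))/u(x_0)$ has mean $1$ and at least
$2|\ell-x_0|$ zeros on $\T$. By Theorem \ref{al} it extends holomorphically
to a fixed strip with the bound $e^{Cr}$. Jensen's formula gives
$|\ell-x_0|\leq Cr$, and therefore $|u(x)|\leq e^{Cr-c|x-\ell|}$.

Fix a small $\eta>0$. Outside a set of measure $Ce^{-cM}$ we have
$r(\theta+x\alpha)\leq\eta(M+|x|)$ for all $x$. Then
$r\leq\eta(M+|\ell|+Cr)$, so $r\leq2\eta(M+|\ell|)$, and \eqref{reg} follows.
\end{proof}

For $k\neq0$ define
$$
b_k^J(\theta)=|\langle\psi_0^\theta,J\psi_k^\theta\rangle|,\qquad
b_k^W(\theta)=|\langle\psi_0^\theta,W_\theta\psi_k^\theta\rangle|,\qquad
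b_k^X(\theta)=|\langle\psi_0^\theta,X\psi_k^\theta\rangle|.
$$
Since $J=i[H_\theta,X]$, we have $b_k^J=\Delta_kb_k^X$. Lemma \ref{basis} with
$M=|k|$ gives
\begin{equation}\label{decay}
\int_\T\big((b_k^J)^2+(b_k^W)^2\big)\,d\theta\leq Ce^{-c|k|}.
\end{equation}

Expanding in the eigenbasis and using covariance, we find
$$
m(A\times A')=\sum_k\int_\T\chi_A(E(\theta))\chi_{A'}(E(\theta+k\alpha))
|\langle\psi_0^\theta,J\psi_k^\theta\rangle|^2d\theta,
$$
and likewise for $m^W$. The integrand is invariant under
$(\theta,k)\mapsto(-\theta,-k)$. Put
$g_k(\theta)=|f(E(\theta))-f(E(\theta+k\alpha))|/\Delta_k(\theta)$. Then for
Borel $h\geq0$,
\begin{equation}\label{sigJ}
\int h\,d\sigma=\pi\sum_{k\neq0}\int_0^{1/2}h(\Delta_k)\,g_k\,(b_k^J)^2d\theta.
\end{equation}
Let $\sigma^*$ be the conductivity measure of the metal with Fermi function
$E\mapsto f(\lambda E)$. By \S\ref{duality},
\begin{equation}\label{sigW}
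\int h\,d\sigma^*=\frac1{4\pi\lambda}\sum_{k\neq0}\int_0^{1/2}
h(\Delta_k/\lambda)\,g_k\,(b_k^W)^2d\theta.
\end{equation}

\section{Conductivity at positive temperature}

Everything in this section follows from one estimate. Let
$$
D_k(t)=\big(\gamma_k^2+16t^2/\varrho_k^2\big)^{1/2},\qquad
\beta_k^W=2/\varrho_k .
$$

\begin{thm}\label{two}
For large $|k|$ there exist $\beta_k^X=|k|/2+O(|k|^{1/2})$ and a set
$\cA_k\subset[-s_k,s_k]$, with $|[-s_k,s_k]\setminus\cA_k|\leq e^{-ck^2}$, such
that uniformly for $t\in\cA_k$ and $B\in\{W,X\}$,
$$
\Delta_k(\theta_k+t)=D_k(t)(1+\Oi),\qquad
b_k^B(\theta_k+t)=\beta_k^B\frac{\gamma_k}{D_k(t)}+\Oi .
$$
\end{thm}

We first deduce the results of the introduction. For the finitely many
remaining $k$, set $\beta_k^X=|k|/2$.

\begin{proof}[Proof of Theorems \ref{metal} and \ref{ins}]
We use only that $f$ is $C^2$ and $g=-f'>0$. For $B\in\{W,X\}$ let
$$
I_k^B(\nu)=\int_{\{\theta\in[0,1/2]:\ \Delta_k>\nu\}}
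\frac{g_k\,(b_k^B)^2}{\Delta_k}\,d\theta .
$$
These integrals are finite by \eqref{low}, even for $\nu=0$. By \eqref{low}
and \eqref{decay}, the region $|\theta-\theta_k|>s_k$ contributes at most
$Ce^{-c|k|}s_k^{-6}$. The exceptional set of Theorem \ref{two} contributes at
most $Ce^{-ck^2}\gamma_k^{-3}$. Both are $\Oi$. On $\theta_k+\cA_k$ we have
$g_k=g(E_k)+\Oi$. Moreover
$$
\int_{-s_k}^{s_k}\frac{\gamma_k^2\,dt}{D_k^3}=\frac{\varrho_k}2+\Oi,\qquad
\int_{-s_k}^{s_k}\frac{dt}{D_k}\leq|k|^C .
$$
Theorem \ref{two} therefore yields
\begin{align*}
I_k^B(0)&=\tfrac12g(E_k)(\beta_k^B)^2\varrho_k+\Oi,\\
I_k^B(\nu)&\leq C|k|^C(\gamma_k/\nu)^2+\Oi\qquad\text{if }\nu\geq4\gamma_k.
\end{align*}

Let $K=\ln(1/\nu)/\ln\lambda$, fix $\epsilon>0$, and let $\nu$ be small. By
(F2) and \eqref{low}, $I_k^B(\nu)=I_k^B(0)$ for $|k|\leq(1-\epsilon)K$. By
(F2) and the second estimate, the terms with $|k|>(1+\epsilon)K$ have bounded
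sum. Hence
$$
S^B((1-\epsilon)K)-C\leq\sum_{k\neq0}I_k^B(\nu)\leq S^B((1+\epsilon)K)+C,
$$
where $S^B(K)=\frac12\sum_{0<|k|\leq K}g(E_k)(\beta_k^B)^2\varrho_k$.

By \eqref{mean1}, $S^W(K)\sim4K\int_\Sigma g\,dE$. So \eqref{sigW} gives
$$
\int_{(\nu,\infty)}\frac{d\sigma^*(s)}s
=\frac1{4\pi}\sum_{k\neq0}I_k^W(\lambda\nu)\sim\frac K\pi\int_\Sigma|f'|\,dE.
$$
The last integral is unchanged when the energy is rescaled, so this is
\eqref{res}. For bounded type, \eqref{mean2} gives
$S^X(K)\sim\frac1{24}K^3\ln K\sum_e\kappa_eg(e)$. By \eqref{sigJ},
$\int_{(\nu,\infty)}s^{-3}d\sigma=\pi\sum_kI_k^X(\nu)$. This proves Theorem
\ref{ins}(3).

Next, by \eqref{mean1}, $\varrho_k$ is bounded along some sequence
$|k|\to\infty$. Fix $0<\epsilon<1$. Along that sequence, the points
$t\in\cA_k$ with $|t|\leq\sqrt\epsilon\gamma_k\varrho_k/4$ show that
eventually
$$
\sigma^*([\gamma_k/\lambda,(1+\epsilon)\gamma_k/\lambda])
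\geq c\sqrt\epsilon\,\gamma_k,
$$
with $c$ independent of $\epsilon$. If $\sigma^*((0,\nu])/\nu$ had a finite
limit $a$, the left side would be $(a\epsilon+o(1))\gamma_k/\lambda$. This is
impossible for small $\epsilon$, which completes the proof of Theorem
\ref{metal}.

For the upper bound in Theorem \ref{ins}(1), let now $K=C_1\ln(1/\nu)$, and
apply \eqref{sigJ} to $h=\chi_{(0,\nu]}$. If $C_1$ is large, the terms with
$|k|>K$ contribute at most $\nu^3$, by \eqref{decay}. Suppose $|k|\leq K$ and
$\Delta_k(\theta_k+t)\leq\nu$ with $t\neq0$. By \eqref{low},
$|t|\leq C\sqrt\nu\leq s_k$ and $\gamma_k\leq\nu$. Hence $|k|\geq cK$, and the
exceptional sets are negligible. For $t\in\cA_k$, Theorem \ref{two} gives
$|t|\leq\nu\varrho_k$ and $b_k^J\leq|k|\nu$. By Lemma \ref{upper},
$$
\bar\sigma(\nu)\leq C\nu^2K^2\sum_{0<|k|\leq K}\varrho_k
\leq C\nu^2K^{2+\tau}\ln K,
$$
and $\tau>\tau(\alpha)$ is arbitrary.

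Finally take $k=q_n$ and $\nu=2\gamma_k$. Since
$\|q_n\alpha\|\leq1/q_{n+1}$, Lemma \ref{edge} with $j=0$ gives
$\varrho_k\geq cq_{n+1}$. For $t\in\cA_k$ with $|t|\leq\gamma_k\varrho_k/4$ we
have $\Delta_k\leq\nu$ and $b_k^J\geq ck\nu$. Thus
$\bar\sigma(\nu)\geq c\nu^2q_n^2q_{n+1}$. As $\ln(1/\nu)\sim q_n\ln\lambda$,
this gives the lower bound in (1), and also (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{diff}]
Here $m$ denotes the correlation measure of the metal, and $s=|E-E'|$. We
have $e^{itH}Xe^{-itH}\delta_0=\int_0^te^{it'H}Je^{-it'H}\delta_0\,dt'$, and
so
$$
t\,\mathcal D(t)=\int_{s>0}\frac{4\sin^2(ts/2)}{s^2}\,dm .
$$
Let $A(\nu)=\int_{s>\nu}s^{-1}dm$. By \eqref{res} with $f(E)=-E$ and (F5),
$A(\nu)\sim a\ln(1/\nu)$, where $a=8(1-1/\lambda)/(\pi^2\ln\lambda)$. By
Fubini's theorem and dominated convergence,
$$
\int_0^{t_*}\mathcal D(t)\frac{dt}t
=\int_0^\infty A(y/t_*)\frac{4\sin^2(y/2)}{y^2}\,dy\sim\pi a\ln t_*.
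$$
The integral over $(0,1)$ is finite, since $\mathcal D(t)\leq Ct$.
\end{proof}

\subsection{Proof of Theorem \ref{two}}

Let $\cA_k$ consist of those $|t|\leq s_k$ for which both $\theta_k\pm t$ are
$k^2$-regular. Lemma \ref{basis} gives the bound on its complement. For
$t\in\cA_k$, the vectors $\psi_0^{\theta_k+t}$ and $\psi_k^{\theta_k+t}$ have
eigenvalues $\cE^\pm(t)=E(\theta_k\mp|t|)$, in some order. Rename them
$\varphi_t^\pm$ accordingly, and let $\Pi_t$ be the projection onto their
span.

\smallskip
\noindent\emph{Step 1: the pair is isolated.} For $t,t'\in\cA_k$ we claim that
\begin{equation}\label{proj}
\|(1-\Pi_{t'})\varphi_t^\pm\|\leq|k|^C|t-t'|+e^{-ck^2}.
\end{equation}
Put $\theta'=\theta_k+t'$. For $|n|>k^2$, \eqref{reg} gives
$|\langle\varphi_t^\pm,\psi_n^{\theta'}\rangle|\leq Ce^{-c|n|}$. For
$|n|\leq k^2$, $n\neq0,k$, we use
\begin{equation}\label{overlap}
(\cE^\pm(t)-E(\theta'+n\alpha))\langle\varphi_t^\pm,\psi_n^{\theta'}\rangle
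=\langle\varphi_t^\pm,(H_{\theta_k+t}-H_{\theta'})\psi_n^{\theta'}\rangle
=O(|t-t'|).
\end{equation}
Both $\|n\alpha\|$ and $\|(n-k)\alpha\|$ exceed $c|k|^{-2\tau}$, which is much
larger than $s_k$. By \eqref{sep}, the energy difference in \eqref{overlap}
is at least $|k|^{-C}$ in modulus. Summing over $n$ proves \eqref{proj}.

\smallskip
\noindent\emph{Step 2: parity.} Choose $t_0\in\cA_k$ with
$0<t_0\leq e^{-ck^2}$, decreasing $c$ if necessary. Set
$u^\pm=\varphi_{t_0}^\pm$ and $\Pi=\Pi_{t_0}$. By Lemma \ref{local},
$\cE^\pm(t_0)=E_k^\pm+O(e^{-ck^2})$.

The reflection $(\cR u)(x)=u(k-x)$ conjugates $H_{\theta_k+t}$ to
$H_{\theta_k-t}$. Hence $\cR u^\pm$ equals $\varphi_{-t_0}^\pm$ up to sign. By
\eqref{proj} it lies within $e^{-ck^2}$ of the range of $\Pi$. As in
\eqref{overlap}, $|\langle\cR u^\pm,u^\mp\rangle|\leq Ct_0/\gamma_k$. Since
$\gamma_k\geq e^{-C|k|}$, each of $u^+,u^-$ is even or odd under $\cR$, up to
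$O(e^{-ck^2})$.

Let $W=W_{\theta_k}$, and let $Y$ be multiplication by
$(x-k/2)\chi_{\{|x-k/2|\leq k^2\}}$. Both anticommute with $\cR$. So in the
basis $u^+,u^-$, for some real $w$ and $z$,
\begin{equation}\label{WY}
\Pi W\Pi=\begin{pmatrix}0&w\\w&0\end{pmatrix}+O(e^{-ck^2}),\qquad
\Pi Y\Pi=\begin{pmatrix}0&z\\z&0\end{pmatrix}+O(e^{-ck^2}).
\end{equation}

\smallskip
\noindent\emph{Step 3: the effective matrix.} We have
$H_{\theta_k+t}=H_{\theta_k+t_0}+tW+O(t^2+t_0)$ and
$\|\Pi H_{\theta_k+t}(1-\Pi)\|\leq C|t-t_0|$. Apply $\Pi$ to the eigenvalue
equation for $\varphi_t^\pm$. With \eqref{proj}, this gives
\begin{equation}\label{eff}
(h(t)-\cE^\pm(t))\Pi\varphi_t^\pm=O(\varepsilon(t)),\qquad
h(t)=\begin{pmatrix}E_k^+&tw\\tw&E_k^-\end{pmatrix},
\end{equation}
where $\varepsilon(t)=|k|^Ct^2+e^{-ck^2}$. The vectors $\Pi\varphi_t^\pm$ are
orthonormal up to $\Oi$. In the basis they form, $h(t)$ equals
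$\operatorname{diag}(\cE^+(t),\cE^-(t))+O(\varepsilon(t))$. By Gershgorin's
theorem,
\begin{equation}\label{split}
\Delta_k(\theta_k+t)=(\gamma_k^2+4w^2t^2)^{1/2}+O(\varepsilon(t)).
\end{equation}

\smallskip
\noindent\emph{Step 4: the parameters.} By Lemma \ref{basis} there is
$t_1\in\cA_k\cap[s_k/2,s_k]$ such that $\theta_k+t_1$ is $|k|^{1/2}$-regular.
Compare \eqref{split} at $t_1$ with Lemma \ref{local}. Since
$c\leq\varrho_k\leq C|k|^\tau$, we obtain
$$
|w|=\frac2{\varrho_k}(1+\Oi).
$$
Also $\varepsilon(t)/D_k(t)=\Oi$ for $|t|\leq s_k$, because
$D_k(t)\geq\max\{\gamma_k,c|k|^{-\tau}|t|\}$. This proves the formula for
$\Delta_k$.

The error in \eqref{eff} is thus $\Oi$ times the distance between the
eigenvalues of $h(t)$. So up to signs and $\Oi$, the vectors $\varphi_t^+$ and
$\varphi_t^-$ are the eigenvectors $(\cos\vartheta,\sin\vartheta)$ and
$(-\sin\vartheta,\cos\vartheta)$ of $h(t)$, where
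$\cos2\vartheta=\gamma_k/D_k(t)+\Oi$. By \eqref{WY},
$$
b_k^W=|w|\cos2\vartheta+\Oi,\qquad b_k^X=|z|\cos2\vartheta+\Oi .
$$
Here we replaced $W_{\theta_k+t}$ by $W$, at a cost $O(s_k)$. We replaced $X$
by $Y$ using orthogonality and \eqref{reg}.

It remains to find $\beta_k^X=|z|$. At $t=t_1$ we have
$|\sin2\vartheta|=1+\Oi$. So $\psi=\psi_0^{\theta_k+t_1}$ satisfies
$|\langle\psi,Y\psi\rangle|=|z|+\Oi$. On the other hand,
$|k|^{1/2}$-regularity gives $\langle\psi,Y\psi\rangle=-k/2+O(|k|^{1/2})$.
\qed

\begin{rem}\label{gaps}
Theorem \ref{two} uses (F2) only through the bounds
$ce^{-C|k|}\leq\gamma_k\leq C_\epsilon\lambda^{-(1-\epsilon)|k|}$ of
\cite{LYZZ}. Its proof recovers the sharp lower bound of \cite{GYZ}, as
follows. By Step 4, $u^+$ and $u^-$ have opposite parities, and each has mass
at least $1/3$ on $|x|\leq|k|^{1/2}$. By (F3) and unique ergodicity, transfer
matrices of length $n$ have norm at most $C_\epsilon\lambda^{(1+\epsilon)n}$,
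uniformly on $\Sigma$. So at $x=\lfloor k/2\rfloor$ both vectors
$(u^\pm(x),u^\pm(x+1))$ have length at least $\lambda^{-(1+2\epsilon)|k|/2}$.
By parity and the eigenvalue equation, their directions are uniformly
transversal. Their determinant has modulus
$(\cE^+(t_0)-\cE^-(t_0))|\sum_{y\leq x}u^+(y)u^-(y)|\leq2\gamma_k$. Hence
$\gamma_k\geq c\lambda^{-(1+2\epsilon)|k|}$ for large $|k|$.
\end{rem}

\section{Conductivity at zero temperature}

A typical Fermi energy is too far from the small gaps for Theorem \ref{two}
to apply. The lower bound in Theorem \ref{zero} comes instead from the next
lemma. It adapts the principle that sign changes of a Wronskian count
intermediate eigenvalues \cite{GST}.

\begin{lemma}\label{adj}
There is $0<\eta<1/2$ such that the following holds for large $M$. Let
$\theta$ be $\eta^2M$-regular and $0<|k|\leq\eta^2M$. Let $I$ be the interval
with endpoints $E=E(\theta)$ and $E'=E(\theta+k\alpha)$. Suppose that
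$|I|\geq e^{-\sqrt M}$, and that
$\dist(E(\theta+n\alpha),I)\geq e^{-\sqrt M}$ for $|n|\leq M$, $n\neq0,k$.
Then $b_k^J(\theta)\geq e^{-M}$.
\end{lemma}

\begin{proof}
The constants below do not depend on $\eta$. Put $K=\eta^2M$,
$u=\psi_0^\theta$ and $v=\psi_k^\theta$. Both vectors are bounded by
$e^{-c|x|}$ for $|x|\geq2K$. Each therefore attains its maximal modulus, which
is at least $cK^{-1/2}$, in $[-2K,2K]$. By the eigenvalue equation,
\begin{equation}\label{uc}
|u(y)|+|u(y+1)|,\ \ |v(y)|+|v(y+1)|\ \geq\ e^{-C(K+|y|)}.
\end{equation}
Let $\omega_x=u(x)v(x+1)-u(x+1)v(x)$. Then $b_k^J=|\sum_x\omega_x|$ and
\begin{equation}\label{wr}
\omega_x-\omega_{x-1}=(E'-E)u(x)v(x).
\end{equation}

We claim that $\omega_x$ has constant sign for $|x|\leq\eta M$. Otherwise
$s\omega_{x-1}+(1-s)\omega_x=0$ for some such $x$ and some $s\in[0,1]$. By
\eqref{wr}, the vectors
$$
(u(x),\,u(x+1)-sEu(x))\qquad\text{and}\qquad(v(x),\,v(x+1)-sE'v(x))
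$$
are then parallel. Choose $a^2+b^2=1$ so that $a$ times the first equals $b$
times the second. Let $\varphi=au$ on $(-\infty,x]$ and $\varphi=bv$ on
$[x,\infty)$. Then $H_\theta\varphi$ equals $E\varphi$ to the left of $x$,
$E'\varphi$ to the right of $x$, and $((1-s)E+sE')\varphi$ at $x$. Therefore
$$
\langle(H_\theta-E)\varphi,(H_\theta-E')\varphi\rangle\leq0 .
$$
Expand this in the eigenbasis. For $|n|>M$, \eqref{reg} gives
$|\langle\varphi,\psi_n^\theta\rangle|\leq Ce^{-c|n|}$. For $|n|\leq M$,
$n\neq0,k$, the coefficient of $|\langle\varphi,\psi_n^\theta\rangle|^2$ is at
least $e^{-2\sqrt M}$. For $n=0,k$ it is zero. Thus
$\varphi=a'u+b'v+O(e^{-cM})$ for some $a',b'$, and
$$
(H_\theta-E)\varphi=b'(E'-E)v+O(e^{-cM}).
$$
The left side vanishes to the left of $x$ and equals $b(E'-E)v$ to the right
of $x$. By \eqref{uc}, both $|b'|$ and $|b-b'|$ are at most $e^{C\eta M-cM}$.
Applying $H_\theta-E'$ bounds $a$ in the same way. For small $\eta$ this
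contradicts $a^2+b^2=1$, and the claim follows.

Let $|u|$ be maximal at $x_0$. By \eqref{wr} and the definition of
$\omega_{x_0}$,
$$
|\omega_{x_0}|+|\omega_{x_0-1}|
\geq c|I|\,|u(x_0)|\,(|v(x_0)|+|v(x_0+1)|)\geq e^{-\sqrt M-C\eta^2M}.
$$
The terms with $|x|>\eta M$ sum to $O(e^{-c\eta M})$, which is negligible in
comparison when $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zero}]
Write $E_F=E(\theta_F)$ with $\theta_F\in(0,1/2)$. By (F1) and (F4), null sets
of $E_F\in\Sigma$ correspond to null sets of $\theta_F$. So we may assume that
$N$ has a finite derivative at $E_F$, that $E(\cdot)$ has a finite derivative
at $\theta_F$, and that
\begin{equation}\label{dio}
\|2\theta_F+n\alpha\|\geq c(1+|n|)^{-1}\ln^{-2}(2+|n|),\qquad n\in\Z .
\end{equation}
In \eqref{sigJ} and \eqref{sigW} we now have $g_k=1/\Delta_k$ if $E_F$
separates $E(\theta)$ from $E(\theta+k\alpha)$, and $g_k=0$ otherwise.

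If $g_k(\theta)\neq0$, both $\theta$ and $\|\theta+k\alpha\|$ lie within
$C\Delta_k$ of $\theta_F$. So $\|k\alpha\|$ or $\|2\theta_F+k\alpha\|$ is at
most $C\Delta_k$, and hence $\Delta_k\geq c|k|^{-\tau}$. By \eqref{decay},
$$
\sigma((0,\nu])+\sigma^*((0,\nu])
\leq C\sum_{|k|\geq c\nu^{-1/\tau}}|k|^\tau e^{-c|k|}
\leq Ce^{-c\nu^{-1/\tau}}.
$$
As $\tau>\tau(\alpha)$ is arbitrary, the inequality holds in both phases. We
now prove the reverse inequality for $\sigma$.

Suppose first that $\tau(\alpha)>1$, and fix $1<\tau'<\tau(\alpha)$. There are
arbitrarily large $k=q_i$ with $d=\|k\alpha\|\leq k^{-\tau'}$. Let
$M=\lceil k/\eta^2\rceil$, so that $M+k<q_{i+1}$. The phases $\theta$ for
which the short arc from $\theta$ to $\theta+k\alpha$ contains $\theta_F$ form
an interval of length $d$. Take such a $\theta$, and $|n|\leq M$ with
$n\neq0,k$. Since $\|n\alpha\|,\|(n-k)\alpha\|\geq d$, the point
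$\theta+n\alpha$ is at distance at least $d$ from the arc. By \eqref{dio}, so
is $-\theta-n\alpha$. As $d\geq ck^{-\tau}$, at least half of these phases are
$\eta^2M$-regular, and by \eqref{sep} Lemma \ref{adj} applies to them. They
also satisfy $\Delta_k\leq Cd$. Therefore
$$
\sigma((0,Cd])\geq ce^{-2M}\geq c\exp(-Cd^{-1/\tau'}),
$$
and we let $\tau'\to\tau(\alpha)$.

Suppose now that $\tau(\alpha)=1$. Let $q=q_i$ and $M=\lfloor q/2\rfloor$.
Recall that $\|n\alpha\|\geq1/(2q)$ for $0<|n|<q$. The intervals of radius
$1/(40q)$ around the points $\theta_k$, $0<k\leq\eta^2M$, are thus disjoint.
By equidistribution, for large $i$ they cover at least a fixed proportion of
any given subinterval of $(0,1/2)$. By the Lebesgue density theorem, almost
every $\theta_F$ is covered for infinitely many $i$.

For such $i$ and the corresponding $k$, take $\theta=\theta_k+t$ with
$1/(40q)<t<1/(20q)$. Then $\theta_F\in(\theta_k-t,\theta_k+t)$ and
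$cq^{-2}\leq\Delta_k\leq C/q$. For $|n|\leq M$, $n\neq0,k$, the distance from
$\|\theta+n\alpha\|$ to $\theta_k$ is at least
$$
\min\{\|t+n\alpha\|,\|t+(n-k)\alpha\|\}\geq\frac1{2q}-t\geq t+\frac1{4q}.
$$
By (F1), Lemma \ref{adj} again applies to at least half of these phases. We
conclude that $\sigma((0,C/q])\geq ce^{-q}$ for infinitely many $q$.
\end{proof}

\end{document}
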